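# Lanford's theorem for inelastic hard spheres

Claude

*Autonomous unpublished manuscript*

**Abstract.** We derive the nonlinear inelastic Boltzmann equation from deterministic inelastic hard spheres in $\mathbb R^d$, $d\ge2$, in the Boltzmann–Grad limit. The restitution coefficient is an arbitrary Borel function of the impact speed with values in $[0,1]$. Convergence holds in total variation on path space, for short times for large data and for all times near vacuum. We also prove that viscoelastic spheres never undergo inelastic collapse, in any number and any dimension. For laws that allow collapse, we show that it affects a vanishing fraction of the gas and that the limit does not depend on the admissible rule used to continue the motion. The proof builds on the cluster expansion on real trajectories of Bodineau, Gallagher, Saint-Raymond and Simonella.

## 1. Introduction

### 1.1 The model

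Fix $d\ge2$ and a Borel function $r:(0,\infty)\to[0,1]$. Spheres of diameter $\varepsilon$ fly freely in $\mathbb R^d$ between contacts. At a contact write $x_j-x_i=\varepsilon\omega$, $g=v_i-v_j$ and $u=g\cdot\omega$. If the impact speed $u$ is positive, the velocities change by

$$v_i\mapsto v_i-J,\qquad v_j\mapsto v_j+J,\qquad J=J(g,\omega)=\tfrac12(1+r(u))\,u\,\omega. \tag{1}$$

This lowers $\sum|v_i|^2$ by $\frac12(1-r(u)^2)u^2$.

A contact is *regular* if neither sphere touches a third one, $u>0$, and the two outgoing velocities differ. The spheres then separate. A trajectory is *regular on* $[0,T]$ if it has finitely many contacts there, all regular. *Inelastic collapse* means infinitely many collisions in finite time.

The two standard laws are constant $r$ and the viscoelastic law $r+cu^{1/5}r^{3/5}=1$, for which $r(0+)=1$ [3, 21]. The associated kinetic equation is

$$\partial_tf+v\cdot\nabla_xf=Q(f,f),\qquad f(0)=f_0, \tag{2}$$

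where

$$\int Q(f,\tilde f)\,\psi\,dv=\int f(v)\tilde f(v_*)\,((v-v_*)\cdot\omega)_+\big[\psi(v-J(v-v_*,\omega))-\psi(v)\big]\,d\omega\,dv_*\,dv. \tag{3}$$

### 1.2 Previous results

For elastic spheres, Lanford [17] derived (2) for short times, and Illner and Pulvirenti [16] did so globally near vacuum. Deng, Hani and Ma [8] reached the whole lifespan of a regular solution, and this has been extended to short-range potentials [9, 18]. All these systems conserve energy and phase-space volume.

For inelastic spheres the analogue of Lanford's theorem has been open; see [10, 12] for explicit statements and [7] for a recent account. There are two obstacles. For constant $r$, each collision contracts phase-space volume by $r^2$, so Lanford's $L^\infty$ estimates lose a factor at each of an uncontrolled number of collisions. Moreover, for small constant $r$, collapse occurs stably in every dimension $d\ge2$ [12].

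The best known derivation in dimension $d\ge2$ is that of Dolmaire and Nota [11]. It gives the *linear* inelastic equation, for particles moving among fixed scatterers. Hierarchies for granular gases and a one-dimensional limit are studied in [6]. Equation (2) was solved near vacuum by Alonso [2].

Even the existence of the particle flow, which is Alexander's theorem [1] in the elastic case, was unknown for the standard laws. Absence of collapse was known on the line for $r$ close to 1 [4], and for three viscoelastic particles on a line [15]. An Alexander-type theorem was proved in [13] for a different, planar model that loses a fixed amount of energy in each sufficiently energetic collision.

### 1.3 Results

**Theorem A.** *Let $N\ge2$ and suppose that*
$$q:=\limsup_{u\downarrow0}\frac{1-r(u)}{1+r(u)}<\frac6{N^3-N}.$$
*Then no trajectory of $N$ spheres has infinitely many regular collisions in a bounded time interval. If, in addition, preimages of null sets under $u\mapsto ur(u)$ are null, then almost every initial configuration has a trajectory that is regular on every bounded interval.*

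The viscoelastic law satisfies both hypotheses for every $N$: here $q=0$, and $ur(u)$ is real-analytic and nonconstant.

When collapse can occur, some continuation rule is needed to define the particle system at all. We allow every rule with the following properties. Call a configuration *non-overlapping* if all its distances $|x_i-x_j|$ exceed $\varepsilon$.

**Definition.** An *admissible dynamics* assigns, for each $\varepsilon>0$, to each finite label set $S$ and each non-overlapping $z_S=(x_i,v_i)_{i\in S}$, Lipschitz paths $x_i^S(t)$, $t\ge0$. They start at $x_i$, are Borel in $z_S$, and satisfy:

* **(D1) Symmetry.** The assignment commutes with relabelling, and the data $(x_i+y,v_i+w)$ produce the paths $x_i^S(t)+y+tw$.
* **(D2) No energy creation.** $\sum|\dot x_i^S(t)|^2\le\sum|v_i|^2$ for almost every $t$.
* **(D3) Locality.** Partition $S$ into groups $A$ and evolve each group separately. Then $x_i^S=x_i^A$ for $i\in A$, up to the first time that separately evolved paths from different groups are within distance $\varepsilon$.
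* **(D4) Consistency.** There are $u_\varepsilon\ge0$ with $u_\varepsilon\to0$ such that the following holds. If $z_S$ has a trajectory that is regular on $[0,T]$ with all impact speeds at least $u_\varepsilon$, then $x^S$ is that trajectory on $[0,T]$.

Section 2 shows that this covers:

1. the true dynamics of viscoelastic spheres;
2. constant $r\in(0,1)$, with collisions made elastic below an arbitrarily small speed $u_\varepsilon>0$;
3. the exact law (1) for any $r$, with an explicit continuation past singular events.

Let $\mu=\varepsilon^{1-d}$. As in [5], the initial configuration is grand canonical, with $N$-particle density

$$\frac1{\mathcal Z}\frac{\mu^N}{N!}\prod_{i\le N}f_0(z_i)\prod_{i<j}\mathbf 1_{|x_i-x_j|>\varepsilon}.$$

Let $\mathcal P=C([0,T];\mathbb R^d)$. The *state* of a path at time $t$ is $(x(t),\dot x(t))$. We use the right derivative (the left one at $T$), set to $0$ if it does not exist. Define

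$$\Pi_\varepsilon=\frac1\mu\sum_i\delta_{x_i(\cdot)},\qquad F_k^\varepsilon=\frac1{\mu^k}\,\mathbb E\sum_{i_1,\dots,i_k\text{ distinct}}\delta_{(x_{i_1}(\cdot),\dots,x_{i_k}(\cdot))}.$$

Two paths *meet* if they come within distance $\varepsilon$ during $[0,T]$. For measures, $\|\cdot\|$ denotes total variation.

**Theorem B.** *There is $c_d>0$, depending only on $d$, with the following property. Let $f_0$ be Borel, let $0<T<\infty$, and suppose that*
$$0\le f_0(x,v)\le a\,e^{-|x|^2-|v|^2},\qquad a\arctan T\le c_d .$$
*Then (2) has a unique mild solution $f$ on $[0,T]$ with a Gaussian bound. There is a finite measure $F$ on $\mathcal P$, depending only on $f_0$ and $r$, whose state at time $t$ has density $f(t)$, such that the following hold for every admissible dynamics as $\varepsilon\to0$.*

1. *For every $k$, $\|F_k^\varepsilon-F^{\otimes k}\|\to0$. In particular, the $k$-particle correlation measure at time $t$ converges to $f(t)^{\otimes k}$ in total variation, uniformly in $t\le T$.*
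2. *There is $c=c(a,d)>0$ such that, for small $\varepsilon$, all Borel $H:\mathcal P\to[-1,1]$ and all $\delta\in(0,1]$,*
$$\mathbb P\big(|\Pi_\varepsilon(H)-F_1^\varepsilon(H)|>\delta\big)\le2e^{-c\mu\delta^2}.$$
3. *For bounded continuous $H$, $\sqrt\mu\,(\Pi_\varepsilon(H)-F_1^\varepsilon(H))$ converges in law to a centred Gaussian with variance (14).*
4. *Consider the connected components of the meeting graph. The expected number of spheres whose component does not follow a regular trajectory on $[0,T]$ is $o(\mu)$.*

If $a\le2c_d/\pi$, every $T$ is allowed. By scaling, for $f_0\le Ae^{-|x|^2/\ell^2-|v|^2/\sigma^2}$ it suffices that $A\sigma^{d+1}T\le c_d$, which is Lanford's time scale.

We do not reach the whole regular lifespan for large data. For constant $r<1$ we show that collapse does not affect the limit, not that it is absent.

### 1.4 Method

The key idea comes from [5]. One regards the system as a gas of clusters of real trajectories, interacting only by exclusion, and applies the Mayer expansion to that gas. The signed trees of Section 4 and the cancellation in Section 6 also come from [5].

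This expansion runs forward in time and integrates only over initial data. We show that it converges under (D1)–(D3) alone, with no invariant measure and no information on the motion inside a cluster. Averaging over Galilean boosts as well as translations makes the bound global in time. Recollisions are then excluded by a linear-algebra argument that needs no regularity of $r$.

Below, $C$ depends only on $d$ unless indicated otherwise, and $\theta=\arctan T$.

## 2. The particle dynamics

The next proof compares the remaining impulse with the remaining energy. It is related in spirit to finite-termination arguments for over-relaxed projections [14].

**Lemma 1.** *Suppose $N$ spheres undergo regular collisions at times $t_1\le t_2\le\dots\to t_*<\infty$ and fly freely in between. Then positions and velocities have limits at $t_*$, some pair is in contact at $t_*$ with zero impact speed, and $q\ge6/(N^3-N)$.*

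*Proof.* Velocities are bounded, so positions have limits $x_i^*$. Let $I_l=|J|$ and $\omega_l$ be the impulse and the normal at collision $l$.

The bounded quantity $M(t)=\sum_ix_i^*\cdot v_i(t)$ jumps at collision $l$, between $i$ and $j$, by
$$I_l\,\omega_l\cdot(x_j^*-x_i^*)=(\varepsilon+o(1))I_l .$$
Hence $\sum I_l<\infty$. So the velocities have limits $v_i^*$, and the impact speeds $u_l\le2I_l$ tend to zero.

Let $\Gamma$ be the graph of pairs that collide infinitely often. It has at least one edge, and each edge satisfies

$$|x_j^*-x_i^*|=\varepsilon,\qquad(x_j^*-x_i^*)\cdot(v_j^*-v_i^*)=0. \tag{4}$$

Take $m$ so large that only pairs of $\Gamma$ collide from collision $m$ on. Put $S_m=\sum_{l\ge m}I_l>0$, and let $y\in\mathbb R^{dN}$ be the value of $v-v^*$ just before collision $m$.

*Lower bound on $|y|$.* Summing the jumps of $M$ gives
$$-\sum_ix_i^*\cdot y_i=(\varepsilon+o(1))S_m .$$
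By conservation of momentum, $y$ sums to zero over each component $K$ of $\Gamma$. We may therefore subtract from $x_i^*$ its mean $\bar x_K$ over the component.

In a connected graph with $k$ vertices, the sum of squared graph distances over all pairs is at most $\sum_{p<k}\sum_{s\le p}s^2=k^2(k^2-1)/12$. To see this, remove the leaves of a spanning tree one at a time. So for $|K|=k$,
$$\sum_{i\in K}|x_i^*-\bar x_K|^2=\frac1k\sum_{i<j\in K}|x_i^*-x_j^*|^2\le\varepsilon^2\,\frac{k^3-k}{12}.$$
Cauchy–Schwarz now gives

$$|y|^2\ge\Big(\frac{12}{N^3-N}-o(1)\Big)S_m^2. \tag{5}$$

*Upper bound on $|y|$.* Write $b_l=v_j^*-v_i^*$ for the pair in collision $l$. Summing the jumps of $|v-v^*|^2$ gives
$$|y|^2=2\sum_{l\ge m}\Big(\frac{1-r(u_l)}{1+r(u_l)}I_l^2+I_l\,\omega_l\cdot b_l\Big).$$
Each velocity varies by at most $S_m$ from collision $m$ on. Hence
$$\varepsilon\omega_l=x_j^*-x_i^*-(t_*-t_l)(b_l+\eta_l),\qquad|\eta_l|\le2S_m .$$
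By (4),
$$\varepsilon\,\omega_l\cdot b_l=-(t_*-t_l)(|b_l|^2+\eta_l\cdot b_l)\le(t_*-t_l)S_m^2 .$$
Therefore $|y|^2\le(2q+o(1))S_m^2$. Comparing with (5) and letting $m\to\infty$ proves the lemma. ∎

**Proof of Theorem A.** The first assertion follows from Lemma 1.

For the second, give the boundary $\Sigma$ of the $N$-sphere phase space its surface measure. Let $\Sigma^-$ and $\Sigma^+$ consist of the configurations with exactly one contact, respectively strictly incoming and strictly outgoing. The remainder $\Sigma^0$ is null.

For $A\subset\Sigma$ put $\hat A=\{(X-tV,V):(X,V)\in A,\ t\ge0\}$. If $A$ is null, then $\hat A$ is Lebesgue-null by the area formula. Since free flight is transversal to $\Sigma^+$, the set $\hat A\cap\Sigma^+$ is then null in $\Sigma$.

The collision map $\mathcal C:\Sigma^-\to\Sigma^+\cup\Sigma^0$ changes only the normal relative velocity, by $u\mapsto-ur(u)$. By the hypothesis and Fubini's theorem, it pulls null sets back to null sets. Thus all the sets
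$$A_0=\Sigma^0,\qquad A_{k+1}=\Sigma^0\cup\mathcal C^{-1}\big(\Sigma^0\cup(\hat A_k\cap\Sigma^+)\big)$$
are null. A trajectory that reaches $\Sigma^0$ after finitely many collisions starts in the null set $\bigcup_k\hat A_k$. Every other trajectory has only regular contacts, and these do not accumulate. ∎

**Existence of admissible dynamics.** Here is one rule that works for any $r$, with $u_\varepsilon=0$. Initially all spheres are *active*. A regular contact between active spheres is resolved by (1). An active sphere with any other kind of contact with active spheres becomes *passive*: from then on it flies freely and is ignored by the others.

If collisions accumulate, Lemma 1 provides limiting velocities and a non-regular contact, so at least two spheres become passive. There are therefore at most $N/2$ accumulation times, and the motion is global. Properties (D1)–(D4) hold by construction. This is example 3.

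Under the hypotheses of Theorem A, almost surely no sphere becomes passive, so this rule gives the true hard-sphere flow. That is example 1. Example 2 is the same construction applied to the coefficient equal to $1$ on $(0,u_\varepsilon)$ and to $r$ elsewhere, which satisfies the hypotheses of Theorem A for all $N$.

## 3. The kinetic equation

For fixed $g$ and $\omega$, the map $v\mapsto v-J$ is a translation. So (3) has the strong form
$$Q(f,\tilde f)(v)=\int(g\cdot\omega)_+\big[f(v+J)\tilde f(v+J-g)-f(v)\tilde f(v-g)\big]\,dg\,d\omega=:Q^+-Q^- .$$
Set
$$\mathcal B(f,\tilde f)(t,x,v)=\int_0^tQ(f,\tilde f)(s,x-(t-s)v,v)\,ds$$
and

$$f^{(1)}(t,x,v)=f_0(x-tv,v),\qquad f^{(n)}=\sum_{k=1}^{n-1}\mathcal B(f^{(k)},f^{(n-k)}). \tag{6}$$

A *mild solution* is a solution of $f=f^{(1)}+\mathcal B(f,f)$. Put $W=1+|x-tv|^2+|v|^2$. A *Gaussian bound* means $|f|\le Ae^{-\beta W}$ for some $A,\beta>0$.

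The following argument is of a standard type (compare [2, 20]). We include it because $r$ is only Borel.

**Lemma 2.** *If $a\theta$ is small enough, depending only on $d$, then $f=\sum_nf^{(n)}$ is the unique mild solution on $[0,T]$ with a Gaussian bound.*

*Proof.* The energy balance of a collision reads
$$|v+J|^2+|v+J-g|^2=|v|^2+|v+2J-g|^2+\tfrac12(1-r^2)u^2 .$$
Let $\tilde g=g-2u\omega$ be the reflection of $g$. Then $v-\tilde g=(v+2J-g)+(1-r)u\omega$. Since $(1-r)^2\le1-r^2$, Cauchy–Schwarz shows that the right side of the energy balance is at least $|v|^2+\frac13|v-\tilde g|^2$. Changing variables from $g$ to $\tilde g$ in $Q^+$, and estimating $Q^-$ directly, we get
$$Q^\pm(e^{-b|\cdot|^2},e^{-b|\cdot|^2})(v)\le Cb^{-(d+1)/2}(1+\sqrt b\,|v|)\,e^{-b|v|^2}.$$

The operators $Q^\pm$ commute with translations in $v$, and
$$W=1+\frac{|x|^2}{1+t^2}+(1+t^2)\Big|v-\frac{tx}{1+t^2}\Big|^2 .$$
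It follows that, locally uniformly in $\beta>0$,
$$Q^\pm(e^{-\beta W},e^{-\beta W})\le C_\beta\,\frac{W}{1+t^2}\,e^{-\beta W}.$$

Let $\beta(t)=1-\arctan t/(2\theta)$ and $\|f\|_*=\sup e^{\beta(t)W}|f|$. The weight $W$ is constant along free flight, and for constant $W$
$$\int_0^t\frac{W}{1+s^2}e^{-\beta(s)W}ds\le2\theta e^{-\beta(t)W}.$$
Hence $\|\mathcal B(f,\tilde f)\|_*\le C\theta\|f\|_*\|\tilde f\|_*$. Since $\|f^{(1)}\|_*\le ea$, the bound on Catalan numbers gives $\|f^{(n)}\|_*\le ea(4Cea\theta)^{n-1}$. For small $a\theta$ the series converges to a solution.

For uniqueness, take two solutions bounded by $Ae^{-\beta W}$. On an interval of length $\delta$, let the exponent decrease linearly from $\beta$ to $\beta/2$. The same estimate bounds the bilinear operator on this interval by $C_\beta\delta$. If the solutions agree at the left endpoint and $2AC_\beta\delta<1$, they agree on the interval. Iterating covers $[0,T]$. ∎

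## 4. The cluster expansion

### 4.1 The gas of clusters

Given initial data $z$, call a label set $A$ a *cluster* if $z_A$ is non-overlapping and the meeting graph of the paths $x^A$ is connected.

For a partition $\pi$ of $[n]=\{1,\dots,n\}$ into clusters, let $x^\pi$ be the paths obtained by evolving each cluster separately. Two clusters *meet* if two of their paths do. Put
$$\varphi(\pi)=\sum_\Gamma(-1)^{\#\text{edges of }\Gamma},$$
where $\Gamma$ runs over the connected spanning subgraphs of the meeting graph of the clusters. We use Penrose's tree inequality [19]: *$|\varphi(\pi)|$ is at most the number of spanning trees of that graph.*

Define a symmetric signed measure on $\mathcal P^n$ by
$$G_n^\varepsilon=\mu^{n-1}\int f_0^{\otimes n}(z)\sum_\pi\varphi(\pi)\,\delta_{x^\pi}\,dz .$$
For bounded Borel $\Phi:\mathcal P\to\mathbb C$, put $\mathcal Z(\Phi)=\mathcal Z\,\mathbb E\prod_i\Phi(x_i(\cdot))$.

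**Lemma 3.** *Whenever the series converges absolutely,*

$$\mathcal Z(\Phi)=\exp\Big(\mu\sum_{n\ge1}\frac1{n!}\,G_n^\varepsilon(\Phi^{\otimes n})\Big). \tag{7}$$

*Proof.* We claim that a non-overlapping configuration has exactly one partition into clusters that do not meet each other, and that $x^\pi$ is then the true motion on $[0,T]$.

Take the components of the true meeting graph. If their separate evolutions met by time $T$, then by (D3) the true paths would meet at the first such time, which is impossible. So these components form a partition of the required kind. Conversely, by (D3) any such partition reproduces the true motion, and hence consists of the components of the true meeting graph.

An overlapping configuration has no such partition. Therefore
$$\mathbf 1_{\text{non-overlapping}}\prod_i\Phi(x_i^{[N]})=\sum_\pi\prod_i\Phi(x_i^\pi)\prod_{\{A,B\}\subset\pi}(1-\mathbf 1_{A\text{ meets }B}).$$
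Expand the last product and group the clusters by connected components of the resulting graph. The exponential formula gives (7) for $s\Phi$, as an identity of formal power series in $s$. The left side is entire in $s$, so the identity holds at $s=1$. ∎

### 4.2 Histories

A *history* $h$ of length $k$ on $[n]$ is a sequence of pairs $e_l=\{i_l<j_l\}$, $1\le l\le k$, that form a forest, each carrying a sign $\pm$. It is *complete* if $k=n-1$. We use the following terms.

* The *aggregates* of $h$ are the components of the forest.
* The *blocks* of $h$ are the components formed by its positive edges alone.
* $h_l$ is the initial segment of length $l$, and $\operatorname{sgn}h$ is the product of the signs.

Suppose the blocks of $h$ are non-overlapping in $z$. The *stage-$l$ paths* are obtained by evolving each block of $h_l$ separately. Let $\tau_l$ be the first time at which the pair $e_l$ is within distance $\varepsilon$ under the stage-$(l-1)$ paths.

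Let $R(h)$ be the set of $z$ with non-overlapping blocks and $\tau_1\le\dots\le\tau_k\le T$. Let $n_0(h,z)$ be the number of $\tau_l$ equal to zero.

**Lemma 4.** *For each $z$ there is an injection $(\pi,\mathcal T)\mapsto h$, from partitions into clusters equipped with a spanning tree of their meeting graph, to complete histories with $z\in R(h)$. The blocks of $h$ are the clusters of $\pi$. Moreover,*

$$\sum_\pi|\varphi(\pi)|\le\sum_{h\text{ complete}}\frac{\mathbf 1_{R(h)}(z)}{n_0(h,z)!}. \tag{8}$$

*Proof.* Order the pairs that meet under $x^\pi$ by their first meeting time, breaking ties lexicographically. Inside each cluster, go through the pairs in this order and keep those that create no cycle, with sign $+$. For each edge of $\mathcal T$, keep the first pair joining its two clusters, with sign $-$. The kept pairs, in order, form a complete history $h$, which determines $(\pi,\mathcal T)$.

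Let $s$ be the first meeting time of $e_{l+1}$ under $x^\pi$. By construction, two labels of the same cluster that meet before time $s$ lie in the same block of $h_l$. Apply (D3) inside each cluster, as in Lemma 3. It shows that the stage-$l$ paths equal $x^\pi$ on $[0,s]$. Hence $\tau_{l+1}=s$, and $z\in R(h)$.

The first $n_0$ edges are negative, because clusters are non-overlapping. Permuting them gives $n_0!$ histories with $z\in R(h)$, the same times and the same $(\pi,\mathcal T)$. Penrose's inequality now gives (8). ∎

### 4.3 The uniform bound

The basic estimate is a Rice-type bound.

**Lemma 5.** *Let $y:[0,\infty)\to\mathbb R^d$ be Lipschitz. Let $X,U$ be independent centred Gaussian vectors with covariance $m^{-1}I$, where $m\ge\frac12$. The first time $\tau$ at which $|y(s)+X+sU|\le\varepsilon$ satisfies*
$$\mathbb P(\tau\in ds)\le Cm^{d/2}\varepsilon^{d-1}\Big(\varepsilon\,\delta_0(ds)+\frac{1+|\dot y(s)|}{1+s^2}\,ds\Big)\quad\text{on }[0,\infty).$$

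*Proof.* The bound on the atom at $0$ follows from the bound $Cm^{d/2}$ on the density of $X$.

Put $Y(s)=y(s)+X+sU$. If $\tau\in(s_1,s_2]$, then $|Y|$ descends from above $\varepsilon$ to $\varepsilon$ in that interval. So
$$\mathbf 1_{\tau\in(s_1,s_2]}\le\liminf_{\eta\downarrow0}\frac1\eta\int_{s_1}^{s_2}|\dot y(s)+U|\,\mathbf 1_{\varepsilon\le|Y(s)|\le\varepsilon+\eta}\,ds .$$

Let $p_s$ be the density of $X+sU$, which has covariance $(1+s^2)m^{-1}I$. Given $X+sU=\xi$, the vector $U$ is Gaussian with mean $s\xi/(1+s^2)$ and covariance at most $2I$. Consequently
$$\sup_\xi\ p_s(\xi)\,\mathbb E\big(|\dot y(s)+U|\ \big|\ X+sU=\xi\big)\le Cm^{d/2}(1+s^2)^{-d/2}(1+|\dot y(s)|).$$
For $\eta\le\varepsilon$ the shell has volume at most $C\varepsilon^{d-1}\eta$. Fatou's lemma and $d\ge2$ finish the proof. ∎

Let $\gamma_n$ be the standard Gaussian measure on $\mathbb R^{2dn}$. Call a Borel set *$h$-invariant* if it is invariant under separate translations and boosts of the aggregates of $h$.

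**Proposition 6.** *There is $C_0=C_0(d)$ such that, for $\varepsilon\le1$,*

$$\|G_n^\varepsilon\|\le\mu^{n-1}\sum_{h\text{ complete}}\int_{R(h)}\frac{f_0^{\otimes n}}{n_0!}\,dz\le n!\,C_0a\,\big(C_0a(\theta+\varepsilon)\big)^{n-1}. \tag{9}$$

*If $h$ is complete and $B$ is $h_k$-invariant, then*

$$\mu^{n-1}\int_{R(h)\cap B}f_0^{\otimes n}\,dz\le C_{n,a}\,\mu^k\gamma_n(B). \tag{10}$$

*Almost everywhere on $R(h)$, the nonzero $\tau_l$ are distinct and smaller than $T$.*

*Proof.* For an aggregate $A$, let $(\bar x_A,\bar v_A)$ be the mean of its initial data. Call the differences $(x_i-\bar x_A,v_i-\bar v_A)$, $i\in A$, its *internal coordinates*. Define
$$E(h)=\sum_A\sum_{i\in A}|v_i-\bar v_A|^2,\qquad\varrho(h)=\prod_A|A|^{d/2},$$
where $A$ runs over the aggregates of $h$. The quantity $E(h_k)$ increases with $k$ and is at most $E:=\sum_i|v_i|^2$.

Fix an integer $L\ge1$. Define measures on $[0,T]^k$ and on $[0,T]$ by
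$$\mathsf Q_k(\Delta)=\sum_{h\text{ of length }k}\varrho(h)\,\gamma_n\big(R(h),\ E(h)\le Ln,\ (\tau_1,\dots,\tau_k)\in\Delta\big),\qquad\lambda=\varepsilon\delta_0+\frac{ds}{1+s^2}.$$
We claim that

$$\mathsf Q_{k+1}\le Cn^2\sqrt L\,\varepsilon^{d-1}\ \mathsf Q_k\otimes\lambda. \tag{11}$$

Fix $h$ of length $k$ and condition on all internal coordinates of its aggregates. By (D1), these determine whether $z\in R(h)$, as well as $E(h)$ and $\tau_1,\dots,\tau_k$. The means of the aggregates remain independent centred Gaussians, with covariances $|A|^{-1}I$.

By (D1) again, the stage-$k$ path of a label $i\in A$ is $\bar x_A+s\bar v_A+y_i(s)$, where $y_i$ is determined by the internal coordinates. Applying (D2) to each block, in the frame of its aggregate, gives
$$\sum_i|\dot y_i(s)|^2\le E(h)\le Ln .$$

Now extend $h$ by a pair $i\in A$, $j\in A'$ from different aggregates. Lemma 5 applies to $\tau_{k+1}$, with $y=y_i-y_j$ and $m=|A||A'|/(|A|+|A'|)$. Merging $A$ and $A'$ multiplies $\varrho$ by exactly $m^{-d/2}$, which cancels the factor $m^{d/2}$ in that lemma. Finally,
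$$\sum_{i<j}(1+|\dot y_i|+|\dot y_j|)\le2n^2\sqrt L .$$
Summing over pairs, signs and $h$ proves (11).

We have $\mathsf Q_0=1$ and $\varrho\ge1$, and $\mathsf Q_{n-1}$ is carried by ordered times. Also
$$\int_{s_1\le\dots\le s_{n-1}}\frac{d\lambda^{\otimes(n-1)}}{n_0!}=\sum_{p=0}^{n-1}\frac{\varepsilon^p\,\theta^{n-1-p}}{p!\,(n-1-p)!}=\frac{(\theta+\varepsilon)^{n-1}}{(n-1)!}.$$
The assumption on $f_0$ gives
$$f_0^{\otimes n}dz\le(Ca)^ne^{-E/2}\,d\gamma_n\le(Ca)^n\sum_{L\ge1}e^{-(L-1)n/2}\,\mathbf 1_{E\le Ln}\,d\gamma_n .$$
Since $Le^{1-L}\le1$, the sum $\sum_L(Le^{1-L})^{n/2}$ is bounded uniformly in $n\ge1$. The middle term of (9) is therefore at most
$$(Ca)^n\,\frac{n^{2(n-1)}(\theta+\varepsilon)^{n-1}}{(n-1)!}.$$
Together with (8) and $n^{2(n-1)}\le e^{2n}n!\,(n-1)!$, this proves (9).

For (10), start the same induction at step $k$, for the single history $h$, with the event $B$ inserted. This is legitimate because $B$ is determined by the internal coordinates at step $k$ and at every later step.

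The last assertion follows from (11), since $\lambda$ has no atom except at $0$. ∎

## 5. The limit of each term

In this section $n$ is fixed.

### 5.1 Tree trajectories

Let $h$ be a history of length $k$. Call the smallest label of each aggregate its *root*. A *parameter* $p$ consists of:

* the initial positions of the roots;
* all initial velocities $V\in\mathbb R^{dn}$;
* event times $0<t_1<\dots<t_k<T$;
* unit vectors $\omega_1,\dots,\omega_k$.

Build piecewise constant velocities $v_i(t)$ from $V$ as follows. Let $g_l=v_{i_l}(t_l-)-v_{j_l}(t_l-)$, and require that $u_l=g_l\cdot\omega_l>0$. At time $t_l$, apply (1) to the pair $e_l$ if its sign is $+$, and do nothing if its sign is $-$. The successive values of the velocities do not depend on the event times.

Let $P(h)$ be the set of such parameters, with the measure
$$d\nu_h=\prod_lu_l\ dx_{\rm roots}\,dV\,dt\,d\omega .$$
Note that $u_l\le2|V|$.

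For $\varepsilon\ge0$ there are unique paths $\xi_i^\varepsilon$ with these velocities and root positions such that $\xi^\varepsilon_{j_l}(t_l)-\xi^\varepsilon_{i_l}(t_l)=\varepsilon\omega_l$ for all $l$. They have the form

$$\xi_i^\varepsilon(t)=\xi_i^0(t)+\varepsilon c_i, \tag{12}$$

where $c_i$ is a signed sum of some of the $\omega_l$, and $c_i=0$ for a root. Let $\Psi_h^\varepsilon(p)$ be their initial configuration.

**Change of variables.** *For $\varepsilon>0$, the map $\Psi_h^\varepsilon$ is injective and sends $\mu^{-k}\nu_h$ to Lebesgue measure on its image.*

To see this, fix $V$. The root positions and the differences $x_{j_l}-x_{i_l}$ are linear coordinates of unit Jacobian on position space. They satisfy
$$x_{j_l}-x_{i_l}=\varepsilon\omega_l+t_lg_l+D_l,$$
where $g_l$ and $D_l$ depend only on $V$ and on the earlier times and normals. The map $(t,\omega)\mapsto\varepsilon\omega+tg$ is injective on $\{g\cdot\omega>0\}$, with Jacobian $\varepsilon^{d-1}g\cdot\omega$. The claim follows by applying Fubini's theorem successively. No derivative of $r$ is involved.

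### 5.2 Recollisions are exceptional

**Lemma 7.** *For almost every $p\in P(h)$ the following holds. If $i\ne j$ lie in the same aggregate and $\xi_i^0(t)=\xi_j^0(t)$ for some $t\in[0,T]$, then $\{i,j\}=e_l$ and $t=t_l$ for some $l$.*

*Proof.* We first choose convenient velocity variables. The vector $g_l$ is the initial relative velocity of $e_l$ plus a function of the earlier $(g_m,\omega_m)$. So, by a triangular measure-preserving substitution, we may use the root velocities and the pairs $(g_l,\omega_l)$ as independent variables in place of $(V,\omega)$.

Consider the functions

$$J,\qquad g,\qquad g-J,\qquad g-2J \tag{13}$$

of $(g,\omega)$, on the set $g\cdot\omega>0$. Each of them lies on a given line through $0$ only on a null set. For $J$, this holds because $J$ is a nonzero multiple of $\omega$. For the other three, fix $\omega$ not orthogonal to the line, and fix $u=g\cdot\omega$. As the tangential part of $g$ varies, the function runs over an affine hyperplane, which meets the line in a single point. That point is a null set because $d\ge2$.

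Hence, almost everywhere, all the vectors (13) are nonzero, and any two of them taken at different events are linearly independent. Fix such velocities and normals. We now vary only the event times.

Let $i=a_0,a_1,\dots,a_b=j$ be the path from $i$ to $j$ in the forest. Let $t$ lie in one of the open intervals into which the event times divide $(0,T)$. Trace the following route in space-time. Start on the world line of $a_0$ at time $t$. Follow it, forward or backward, to the event $\{a_0,a_1\}$, and switch there to the world line of $a_1$. Continue in this way, ending on the world line of $j$ at time $t$.

The *corners* of the route are the switches and the positive events passed between switches. Since $h$ is a forest, no event occurs twice as a corner. Let $s_1,\dots,s_c$ be the times of the corners and $w_0,\dots,w_c$ the velocities on the straight pieces. Then
$$\xi_i^0(t)-\xi_j^0(t)=(w_0-w_c)\,t+\sum_{m=1}^c(w_m-w_{m-1})\,s_m .$$
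For a given interval, the list of corners and the $w_m$ do not depend on the values of the event times. The formula extends to the closed interval by continuity. Up to sign, $w_m-w_{m-1}$ is one of the vectors (13) at the $m$-th corner.

If $c=1$, then $\{i,j\}$ is an edge with event time $s_1$. The difference equals $(w_0-w_1)(t-s_1)$ and vanishes only at $t=s_1$.

If $c\ge2$, a coincidence forces $\sum_m(w_m-w_{m-1})s_m\in\mathbb R(w_0-w_c)$. The coefficients of $s_1$ and $s_2$ are linearly independent. So this condition confines $(t_1,\dots,t_k)$ to a proper linear subspace, which is a null set. There are only finitely many pairs and intervals, and the lemma follows. ∎

For $k'\le k$, the *$k'$-truncation* of $\xi^\varepsilon$ follows $\xi^\varepsilon$ up to and including event $k'$ and flies freely afterwards. Call $p$ *$\varepsilon$-good* if all $u_l\ge u_\varepsilon$ and the following holds in every $k'$-truncation:

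> Labels in the same aggregate of $h_{k'}$ stay at distance greater than $\varepsilon$ on $[0,T]$, with two exceptions. Each pair $e_l$, $l\le k'$, is in contact at time $t_l$. If its sign is $-$, it is also unconstrained after $t_l$.

*Almost every $p$ is $\varepsilon$-good for all sufficiently small $\varepsilon$.* Indeed, apply Lemma 7 to each $h_{k'}$ and use (12). By compactness, this gives all the required inequalities except those for the pair $e_l$ in a small fixed neighbourhood of $t_l$.

In that neighbourhood, the relative position before the event is $\varepsilon\omega_l+(t_l-t)g_l$. Its length exceeds $\varepsilon$ because $u_l>0$. After a positive event it is $\varepsilon\omega_l-(t-t_l)(g_l-2J)$. Its length exceeds $\varepsilon$ because $(g_l-2J)\cdot\omega_l\le0$ and, almost everywhere, $g_l-2J\ne0$.

Let $\mathcal G(h)$ be the image of the $\varepsilon$-good parameters under $\Psi_h^\varepsilon$. For $z\in\mathcal G(h)$, each block of $h_{k'}$ follows a regular trajectory in the $k'$-truncation. By (D4), the truncations are exactly the stage paths. Thus $\mathcal G(h)\subset R(h)$, with $\tau_l=t_l$.

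**Lemma 8.** *For every complete history $h$,*
$$\mu^{n-1}\int_{R(h)\setminus\mathcal G(h)}f_0^{\otimes n}\,dz\longrightarrow0 .$$

*Proof.* The set $\{|x_{i_1}-x_{j_1}|\le\varepsilon\}$ is $h_1$-invariant and has Gaussian measure $O(\varepsilon^d)$. By (10), the case $\tau_1=0$ contributes $O(\varepsilon)$. By Proposition 6 we may then assume that $0<\tau_1<\dots<\tau_{n-1}<T$.

The set $\mathcal G(h_0)$ is the whole space. Let $k$ be the first index with $z\notin\mathcal G(h_k)$. Since $z\in\mathcal G(h_{k-1})$, the stage-$(k-1)$ paths are tree trajectories, and they are straight after $\tau_{k-1}$.

At time $\tau_k$ the pair $e_k$ reaches distance $\varepsilon$ with impact speed $u_k\ge0$. For fixed earlier parameters, $u_k=0$ confines $x_{j_k}-x_{i_k}$ to the null set $\{\varepsilon\omega+tg_k+D_k:\ g_k\cdot\omega=0,\ t\in\mathbb R\}$. So, outside a null set, $z$ belongs to
$$B_k=\Psi^\varepsilon_{h_k}\big(\{p\in P(h_k):p\text{ is not }\varepsilon\text{-good}\}\big).$$

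Goodness involves only relative motion inside aggregates, so $B_k$ is $h_k$-invariant. By the change of variables and dominated convergence,
$$\mu^k\gamma_n(B_k)\le\int_{\text{not }\varepsilon\text{-good}}e^{-(|V|^2+|x_{\rm roots}|^2)/2}\,d\nu_{h_k}\longrightarrow0 .$$
Now apply (10) and sum over $k$. ∎

Whatever follows the first defect, including collapse, has thus been controlled by (10) alone.

### 5.3 Convergence

Define
$$G_n^0=\sum_{h\text{ complete}}\operatorname{sgn}h\int_{P(h)}f_0^{\otimes n}(\Psi_h^0p)\,\delta_{\xi^0}\,d\nu_h(p).$$
The integrals converge absolutely, since $f_0^{\otimes n}(\Psi_h^\varepsilon p)\le a^ne^{-|x_1|^2-|V|^2}$ for all $\varepsilon\ge0$.

**Proposition 9.** *As $\varepsilon\to0$, $G_n^\varepsilon\to G_n^0$ against bounded continuous functions, and the first marginals converge in total variation.*

*Proof.* If $z\in\mathcal G(h)$, the blocks of $h$ form a partition $\pi$ into clusters, and $x^\pi=\xi^\varepsilon$. The only pairs that meet are the edges of $h$. Hence the meeting graph of the clusters is a tree, $\varphi(\pi)=\operatorname{sgn}h$, and the injection of Lemma 4 returns $h$.

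For a partition that does not arise in this way, every spanning tree is sent to a history with $z\in R(h)\setminus\mathcal G(h)$. By Penrose's inequality and Lemma 8, these partitions contribute $o(1)$ in total variation. The change of variables therefore gives
$$G_n^\varepsilon=\sum_h\operatorname{sgn}h\int_{\varepsilon\text{-good}}f_0^{\otimes n}(\Psi_h^\varepsilon p)\,\delta_{\xi^\varepsilon}\,d\nu_h+o(1).$$

The weights $\mathbf 1_{\varepsilon\text{-good}}\,f_0^{\otimes n}\circ\Psi_h^\varepsilon$ converge to $f_0^{\otimes n}\circ\Psi_h^0$ in $L^1(\nu_h)$. The indicator tends to $1$ almost everywhere. For the other factor, fix $(V,t,\omega)$ and integrate in $x_1$ first. By (12), each $f_0(\cdot,v_i)\in L^1\cap L^\infty$ is translated by $\varepsilon c_i$, and translations are continuous in $L^1$. The Gaussian bound above gives domination in the remaining variables.

Finally, $\xi^\varepsilon\to\xi^0$ uniformly, and $\xi_1^\varepsilon=\xi_1^0$ exactly, because $1$ is the root. Both assertions follow. ∎

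## 6. Proof of Theorem B

Choose $c_d$ so small that Lemma 2 applies and $C_0c_d\le1/20$. For $\varepsilon\le\min(\theta,1)$, (9) gives
$$\|G_n^\varepsilon\|\le n!\,C_0a\,10^{1-n}.$$
By Proposition 9 the same bound holds for $G_n^0$. In particular, (7) holds whenever $\sup|\Phi|\le3$.

### 6.1 Propagation of chaos

Let $G^\varepsilon_{n,k}$ be the marginal of $G_n^\varepsilon$ on the first $k$ paths, and put
$$\kappa_k^\varepsilon=\sum_{n\ge k}\frac{G_{n,k}^\varepsilon}{(n-k)!}.$$
Then $\|\kappa_k^\varepsilon\|\le Ca\,k!\,9^{-k}$. Taking $\Phi=1+\phi$ in (7), with $|\phi|\le1$, and dividing by $\mathcal Z=\mathcal Z(1)$, we get
$$\sum_{k\ge0}\frac{\mu^k}{k!}F_k^\varepsilon(\phi^{\otimes k})=\exp\Big(\mu\sum_{k\ge1}\frac{\kappa_k^\varepsilon(\phi^{\otimes k})}{k!}\Big).$$
Symmetric measures are determined by their values on tensor powers. Hence
$$F_k^\varepsilon=\sum_{\rho\text{ partition of }[k]}\mu^{|\rho|-k}\bigotimes_{A\in\rho}\kappa^\varepsilon_{|A|}.$$
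Thus $F_1^\varepsilon=\kappa_1^\varepsilon$ and $\|F_k^\varepsilon-(F_1^\varepsilon)^{\otimes k}\|\le C_{k,a}/\mu$.

By Proposition 9 and dominated convergence in $n$, $F_1^\varepsilon$ converges in total variation to
$$F:=\sum_{n\ge1}\frac{G_{n,1}^0}{(n-1)!}.$$
This proves $\|F_k^\varepsilon-F^{\otimes k}\|\to0$. The measure $F$ is nonnegative, being a limit of nonnegative measures, and its definition involves only $f_0$ and $r$.

### 6.2 Identification of the limit

We show that the time-$t$ state under $G^0_{n,1}/(n-1)!$ has density $f^{(n)}(t)$, as defined in (6).

For $n\ge2$, flip the last sign of a complete history $h$. This leaves $P(h)$, $\nu_h$ and $\Psi_h^0$ unchanged and reverses $\operatorname{sgn}h$. Up to a null set, it changes the state of label $1$ at time $t$ only if $t_{n-1}<t$ and $1\in e_{n-1}$. All other terms therefore cancel in pairs.

For each $x$, define a signed measure on velocities by
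$$M_n(t,x,dv)=\frac1{(n-1)!}\sum_h\operatorname{sgn}h\int_{t_{n-1}<t}f_0^{\otimes n}(\Psi_h^0p)\,\delta_{v_1(t)}(dv)\prod_lu_l\ dV\,dt_1\cdots dt_{n-1}\,d\omega,$$
where $x_1$ is chosen so that $\xi_1^0(t)=x$. For $n=1$ there is no time restriction. The substitution $x_1\mapsto x$ is a translation. By the cancellation just noted, the time-$t$ state under $G^0_{n,1}/(n-1)!$ is $M_n(t,x,dv)\,dx$. Clearly $M_1=f^{(1)}dv$.

For $n\ge2$ we may further restrict to histories whose last edge is $\{1,j\}$ for some $j$. Let $s<t$ be its time. Removing this edge splits the labels into sets $A\ni1$ and $A'\ni j$, each carrying a complete history with all times smaller than $s$.

Summing over the interleavings of these two histories makes their time variables independent. In place of $x_1$, use the common position $y=\xi^0_1(s)=\xi^0_j(s)$ as the translation variable. The weight then factors into the weights of the two histories and the factor $((v-v_*)\cdot\omega)_+$, where $v$ and $v_*$ are the incoming velocities of $1$ and $j$.

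There are $(n-1)!/\big((k-1)!\,(n-k-1)!\big)$ triples $(A,A',j)$ with $|A|=k$. After relabelling, we obtain for bounded Borel $\psi$
$$\begin{aligned}\int\psi\,M_n(t,x,dv)\,dx=\sum_{k=1}^{n-1}\int_0^t\!ds\int&dy\,d\omega\;M_k(s,y,dv)\,M_{n-k}(s,y,dv_*)\,((v-v_*)\cdot\omega)_+\\&\times\big[\psi(y+(t-s)v',v')-\psi(y+(t-s)v,v)\big],\end{aligned}$$
with $v'=v-J(v-v_*,\omega)$. The two terms in the bracket come from the two signs of the last edge.

By (3), this is the recursion (6). By induction, $M_n(t,x,dv)\,dx=f^{(n)}(t,x,v)\,dx\,dv$ for every $t$. Summing over $n$ and using Lemma 2 shows that the state at time $t$ under $F$ has density $f(t)$. This completes the proof of assertion 1.

### 6.3 Concentration and fluctuations

Let $|H|\le1$. By (7), the function
$$\Lambda_\varepsilon(s)=\sum_{n\ge1}\frac1{n!}\,G_n^\varepsilon\big((e^{sH})^{\otimes n}-1\big)$$
satisfies $\mathbb E\,e^{s\mu\Pi_\varepsilon(H)}=e^{\mu\Lambda_\varepsilon(s)}$. It is analytic and bounded by $Ca$ on the disc $|s|\le1$, with $\Lambda_\varepsilon(0)=0$ and $\Lambda_\varepsilon'(0)=F_1^\varepsilon(H)$.

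Cauchy's estimates give $|\Lambda_\varepsilon(s)-sF_1^\varepsilon(H)|\le Ca|s|^2$ for $|s|\le\frac12$. The exponential Markov inequality, with $s$ a small multiple of $\pm\delta$, proves assertion 2.

If $H$ is continuous, Proposition 9 and dominated convergence show that $\Lambda_\varepsilon''(0)$ tends to

$$\sigma^2(H)=\sum_{n\ge1}\frac1{n!}\int\Big(\sum_{i=1}^nH(\xi_i)\Big)^2\,dG_n^0(\xi). \tag{14}$$

Third derivatives are uniformly bounded near $0$. So for real $s$,
$$\mu\Lambda_\varepsilon(is/\sqrt\mu)-is\sqrt\mu\,F_1^\varepsilon(H)\longrightarrow-\tfrac12s^2\sigma^2(H).$$
Lévy's continuity theorem proves assertion 3.

### 6.4 Singular events are rare

Call a cluster *irregular* if its motion on $[0,T]$ is not a regular trajectory. By the proof of Lemma 3, each component of the true meeting graph is a cluster and moves as if it were alone.

In the expected number of spheres in irregular components, drop all constraints between the component and the remaining spheres. The sum over the remaining spheres then equals $\mathcal Z$. So this expectation is at most
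$$\mu\sum_{n\ge2}\frac{\mu^{n-1}}{(n-1)!}\int f_0^{\otimes n}\,\mathbf 1_{[n]\text{ is an irregular cluster}}\,dz .$$

By Lemma 4, the data of an irregular cluster lie in $R(h)\setminus\mathcal G(h)$ for some complete history $h$ with only positive signs. For such a history $n_0=0$. Hence the $n$-th term of the sum is at most $nC_0a\,10^{1-n}$ by (9), and it tends to zero by Lemma 8. The expectation is therefore $o(\mu)$. This proves assertion 4 and completes the proof of Theorem B. ∎
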